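\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remarks}[definition]{Remarks}
\newtheorem{examples}[definition]{Examples}
\newtheorem{algorithm}[definition]{Procedure}
\newenvironment{prf}[1]{\trivlist
\item[\hskip \labelsep{\it #1.\hspace*{.3em}}]}{~\hspace{\fill}~$\Box$\endtrivlist}
\newenvironment{proof}{\begin{prf}{Proof}}{\end{prf}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\adeg}{\widehat{\deg}\,}

\begin{document}
\title{The inverse problem for linear differential equations with finite Galois group in polynomial time}
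\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that algebraic branch points are given, together with monodromy matrices which generate a finite irreducible group $G\subset{\rm GL}_n(\C)$. We describe a deterministic procedure that computes, exactly, a differential operator of order $n$ with this monodromy. Its running time is polynomial in the length of the input and in a given bound for the degree of the field of moduli. The order of $G$ enters only through its logarithm.

Applied to permutations, the method shows that Riemann's existence theorem is effective in polynomial time. An equation for a branched covering of the line, for instance a Belyi map, is obtained from its monodromy in time polynomial in the length of the input and the degree of the field of moduli. Both results rest on a polynomial bound for the heights of these equations.
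\footnote{key words: differential Galois theory, inverse problem, Riemann existence theorem, Belyi maps, heights, complexity}
\end{abstract}

\section{\rm Introduction}

Let $S=\{s_1,\dots,s_r\}$ be a non-empty set of non-zero algebraic numbers. The group $\Gamma=\pi_1(\C\setminus S,0)$ is free on loops $\gamma_1,\dots,\gamma_r$ around these points. A {\it monodromy datum} consists of $S$ and a homomorphism $\rho:\Gamma\to{\rm GL}_n(\C)$ with finite image $G$. We write $g_j=\rho(\gamma_j)$.

An operator $L\in\C(z)[\frac{d}{dz}]$ of order $n$ {\it has monodromy $\rho$} if it has a basis $y=(y_1,\dots,y_n)$ of algebraic solutions, unramified outside $S\cup\{\infty\}$, which is changed into $yg_j$ by continuation along $\gamma_j$. Apparent singularities are allowed. The differential Galois group of $L$ is then $G$. Riemann's existence theorem guarantees that $L$ exists, with algebraic coefficients, but does not tell what these are. To find them is the inverse problem, direction (i) in the paper \cite{PST} of van der Put, Sanabria Malag\'on and Top.\\

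For $n=2$ one has the list of Schwarz and Klein's pullback theorem. For $n=3$ there are Hurwitz' equation \cite{H}, the tables of \cite{PU} and the standard equations of \cite{Ber}. For general $n$, the procedure of \cite{PST} produces an operator once the invariants of $G$ and a suitable evaluation of them are known. It does not start from the monodromy. Modular curves are considered in \cite{KS}.

If the $g_j$ are permutations, one asks instead for an equation $F(z,y)=0$ of the corresponding covering. Many methods for this work well in practice, see \cite{SV,KMSV,BKW}, and the results can be certified \cite{GV}. We know of no proof of a polynomial running time, even for three branch points. The bound of Bilu and Strambi \cite{BS} for the logarithmic height of $F$ grows faster than exponentially with the degree. Javanpeykar \cite{J} bounds Arakelov invariants of the covering curve by a polynomial in the degree, for a fixed branch locus.\\

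Here we treat all $n$, all $G$ and all $S$. The {\it input} consists of:
\begin{itemize}
\item a number field $k\subset\C$, given by the minimal polynomial of a generator and an approximation which isolates that generator;
\item the points $s_j\in k$ and the matrices $g_j\in{\rm GL}_n(k)$;
\item a number $\xi\in\Q(i)^*$ such that the half-lines $s_j+\mathbb{R}_{\ge0}\xi$ are disjoint and miss $0$.
\end{itemize}
The loop $\gamma_j$ turns counterclockwise around $s_j$, crosses the $j$th half-line once and avoids the others. We write $\ell$ for the bit length of the input, with polynomials and matrices written out in full. Time is counted in bit operations.

The {\it field of moduli} $K_\rho$ is the fixed field of those $\sigma\in{\rm Aut}(\C/k)$ which carry the differential module of $L$ to an isomorphic one. The field of moduli $K_X\supset k$ of a covering $X\to\PP^1$ is defined in the same way. The coefficients of any answer generate over $k$ a field that contains the field of moduli. Its degree must therefore appear in the running time.

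\begin{theorem}\label{main}
There is a deterministic algorithm which, given an irreducible monodromy datum and an integer $D\ge[K_\rho:\Q]$, computes a number field $K'\subset\C$ and an operator $L\in K'[z][\frac{d}{dz}]$ of order $n$ with monodromy $\rho$. The running time is bounded by a polynomial in $\ell$ and $D$.
\end{theorem}

\begin{theorem}\label{covers}
There is a deterministic algorithm which, given $S$ and permutations $g_1,\dots,g_r$ generating a transitive subgroup of $S_d$, computes a number field $K'\subset\C$ and a polynomial $F\in K'[z,y]$, monic of degree $d$ in $y$, which defines the covering $X\to\PP^1$ with this monodromy. The running time is bounded by a polynomial in $\ell$ and $[K_X:\Q]$. No bound for $[K_X:\Q]$ has to be supplied.
\end{theorem}

Let $h$ denote the absolute logarithmic height and put $h_S=\sum_jh(s_j)$. The height of $L$ or $F$ is that of the projective point formed by all its coefficients.

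\begin{theorem}\label{heights}
There is an absolute constant $c$ such that $L$ and $F$ can be chosen with degrees in $z$ at most $(2nr)^c$ and $(2dr)^c$, and with
\[h(L)\le(2nr)^c\,[\Q(\chi):\Q]\,(1+h_S+\log\#G),\qquad h(F)\le(2dr)^c\,(1+h_S).\]
Here $\chi$ is the character of $\rho$.
\end{theorem}

The order of $G$ need not be polynomial in $\ell$, as $S_{n+1}\subset{\rm GL}_n(\Z)$ shows. Thus the algorithm of Theorem \ref{main} cannot write down the Picard--Vessiot field. It computes only one isotypic component of the space of holomorphic differentials on the Picard--Vessiot curve.

The use of these differentials goes back to \cite{H,PU}. The plan of combining a height bound with a numerical approximation is that of Couveignes and Edixhoven \cite{EC}. For Belyi maps it is proposed in \cite[Remark 5.31]{KMSV}, where the conditioning of the linear equations is left open. Our height bound uses the slope method of Bost \cite{Bo}.\\

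Section~\ref{two} defines the space $W$ of differentials that will be computed.\\
Section~\ref{three} bounds its height.\\
Section~\ref{four} approximates $W$ by a well conditioned least squares problem.\\
Section~\ref{five} passes from $W$ to $L$ and $F$ and proves the three theorems.\\
Section~\ref{six} gives consequences and examples.

\section{\rm Objects attached to a monodromy datum}\label{two}

We treat two cases together. In {\it case A}, $\rho$ is irreducible. In {\it case B}, $\rho$ is a transitive permutation representation and $n=d$.

We write $a\ll b$ if $a\le2^{\ell^c}b$ for an absolute constant $c$. Polynomial bounds always have absolute constants. We use freely that linear algebra and factorization over number fields, and the approximation and comparison of algebraic numbers, take polynomial time. The first lemma is well known, compare \cite{BBR}.

\begin{lemma}\label{size}
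One has $\#G\ll1$, and $\|g\|\ll1$ for all $g\in G$. The eigenvalues of the elements of $G$ are roots of unity of order at most $2(n[k:\Q])^2$.
\end{lemma}
\begin{proof}
An eigenvalue has degree at most $n[k:\Q]$, which gives the last statement. The algebra spanned by $G$ has a basis $w_1,w_2,\dots$ consisting of at most $n^2$ words of length at most $n^2$ in the $g_j$. It is semisimple, so the matrix $({\rm tr}\,w_aw_b)$ is invertible, and the inverse has norm $\ll1$. Hence $g\in G$ is determined by the numbers ${\rm tr}\,gw_a$, and $\|g\|\ll\max_a|{\rm tr}\,gw_a|\le n$. Each of these traces is a sum of $n$ of the above roots of unity. This bounds $\#G$.
\end{proof}

\noindent (1) {\it A quadratic twist.} Let $p\in\Q[z]$ be the polynomial of degree $6$ with $p(0)=1$ whose zeros are the six smallest positive integers outside $S$. Then $\sqrt p\in\Q[[z]]$. Let $\eta$ be the monodromy character of $\sqrt p$. We add the zeros of $p$ to $S$, replace $G$ by $G\times\{\pm1\}$, and replace $\rho$ by $\rho\otimes\eta$.

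{\it In \S\S\ref{two}--\ref{five} the symbols $S,r,\Gamma,G,\rho,\chi$ refer from now on to the twisted datum}, and $G_0,\rho_0$ to the original one. The representation $\rho$ of $G$ need not be faithful. The bounds of Lemma \ref{size} persist, and at some point of $S$ the local monodromy of $\rho$ is $-1$. We put $Q=\prod_{s\in S}(z-s)$.\\

\noindent (2) {\it The curve and its differentials.} Let $Y\to\PP^1$ be the Galois covering defined by $\Gamma\to G$, with base point $P$ above $0$. Expansion at $P$ embeds $\C(Y)$ in $\C((z))$. The group $G$ acts on it by analytic continuation, and we compose loops so that this is a left action.

Let $\Omega$ be the space of holomorphic differentials on $Y$, with norm $\|\omega\|^2=\frac i2\int_Y\omega\wedge\overline\omega$. We identify $\omega=u\,dz$ with $u\in\C[[z]]$. Let
\[\cH=\{\omega=(\omega_1,\dots,\omega_n)\in\Omega^n\ |\ g\omega=\omega\rho(g)\mbox{ for all }g\in G\}.\]
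For vector valued forms, $\|\ \|$ is defined with the $G$-average of the standard Hermitian form on $\C^n$. By Lemma \ref{size} the two Hermitian forms agree up to factors $\ll1$.\\

\noindent (3) {\it The space $W=e\Omega$.} In case A, $e=\frac n{\#G}\sum_g\chi(g^{-1})g$, so that $W$ is the $\rho$-isotypic part of $\Omega$. In case B, $e=\frac1{\#G'}\sum_{g\in G'}\eta(g)g$, where $G'\subset G$ is the stabilizer of the first sheet of $X$. We put $I=\{1,\dots,n\}$ in case A and $I=\{1\}$ in case B.

Let $e=e_1,\dots,e_\tau$ be the distinct Galois conjugates of the idempotent $e\in\overline\Q[G]$. Then $\tau=[\Q(\chi):\Q]$ in case A and $\tau=1$ in case B.\\

\noindent (4) {\it The field $K$.} In case A, $K=K_\rho$. In case B, $K\supset k$ is the field of moduli of $X$ together with the image of $P$. In that case $[K:K_X]\le d$.

\begin{lemma}\label{W}
{\rm (a)} Each $e_i\Omega$ lies in a $G$-stable subspace of $\Omega$ of dimension at most $rn^2$.\\
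{\rm (b)} $W\ne0$. In case B, $\sqrt p\,W$ generates the field $\C(X)$ over $\C(z)$.\\
{\rm (c)} The map $\cH^I\to\Omega$, $(\omega^{(l)})_{l\in I}\mapsto\sum_l\omega^{(l)}_l$, has image $W$, and every $u\in W$ has a preimage of norm $\ll\|u\|$.\\
{\rm (d)} $W\subset\C[[z]]$ is stable under the action of ${\rm Aut}(\C/K)$ on coefficients.
\end{lemma}
\begin{proof}
(a). Taking periods embeds $\cH$ in the first cohomology of $\Gamma$ with values in an $n$-dimensional representation. Hence $\dim\cH\le rn$. The components of the elements of $\cH$ span a $G$-stable space, which contains $W$ by (c). For the other $e_i$ one uses the conjugates of $\rho$.

(b). Let $Y_0$ be the Galois covering with group $G_0$. Let $f:X'\to\PP^1$ denote $Y_0$ in case A and $X$ in case B. For $v\in\C(X')$, the form $v\,dz/\sqrt p$ is holomorphic on $Y$ if and only if $v\,dz\in H^0(X',\Omega^1(3f^*\infty))$. This line bundle is very ample, which settles case B. Since $H^1(X',\Omega^1(2f^*\infty))=0$, its sections take arbitrary values on $f^{-1}(0)$. In case A they therefore contain the regular representation of $G_0$.

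(c). The image lies in $W$. Let $u\in W$. In case A take $\omega^{(l)}=\frac n{\#G}\sum_g(gu)\,b_l\,\rho(g)^{-1}$, where $b_l$ is the $l$th standard row vector. In case B take the vector with $l$th component $g^{(l)}u$, where $g^{(l)}\in G_0$ sends $1$ to $l$.

(d). In case A let $y$ be a basis of solutions as in \S1 of an operator with monodromy $\rho_0$, and let $\mathcal Y$ be its Wronskian matrix. If a row vector $v$ of functions on $Y_0$ satisfies $gv=v\rho_0(g)$, then $v\mathcal Y^{-1}$ is rational. So the $\rho_0$-isotypic part $E$ of $\C(Y_0)$ is the $\C(z)$-span of the $y_l^{(j)}$. This span depends only on the differential module, and is therefore stable under ${\rm Aut}(\C/K)$. In case B the field $E=\C(X)\subset\C((z))$ is stable by the definition of $K$. In both cases $W$ consists of the $u\in E/\sqrt p$ for which $u\,dz$ has no poles. Automorphisms of $\C$ preserve this condition.
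\end{proof}

We say that $u\in\C(Y)$ has {\it growth at most $B$} if it is holomorphic above $\C\setminus S$ and its branches are $O(|z-s|^{-B})$ at each $s\in S$ and $O(|z|^B)$ at $\infty$. The elements of $\Omega$ have growth at most $1$. The next lemma is a form of the Fuchs relation.

\begin{lemma}\label{wronski}
Let $U\subset\C(Y)$ be a $G$-stable space of dimension $m$, consisting of functions of growth at most $B\in\Z_{\ge0}$. Put $Z=Z(m,B)=(m+1)(r+1)(B+m)$.\\
{\rm (a)} A non-zero $u\in U$ vanishes at $P$ to order less than $Z$.\\
{\rm (b)} $U$ is the solution space of an operator of order $m$ whose coefficients are polynomials of degree at most $Z$.\\
{\rm (c)} Let $a$ be the leading coefficient of such an operator and let $T\in{\rm End}_G(U)$. Then $u\mapsto(aQ)^ZTu$ is given by an operator of order less than $m$ whose coefficients are polynomials of degree at most $Z(Z+r+1)$.
\end{lemma}
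\begin{proof}
Let $\mathbf u$ be a row vector forming a basis of $U$. Consider the $m+1$ rows $Q^{B+j}\mathbf u^{(j)}$, $0\le j\le m$. Their entries are bounded near $S$ and are $O(|z|^b)$ at $\infty$, with $b=(r+1)(B+m)$. Continuation along a loop multiplies all rows by the same matrix. So the minor which omits row $j$ has the form $p_j\prod_s(z-s)^{\alpha_s}$. Here $0\le\alpha_s<1$ does not depend on $j$, and $p_j$ is a polynomial of degree at most $mb$. Moreover $p_m\ne0$.

The relation $\sum_j(-1)^jp_jQ^{B+j}\mathbf u^{(j)}=0$ gives (b). If some $u$ vanishes to order $\nu$, then the Wronskian vanishes to order at least $\nu-m+1$. Hence $\nu<mb+m\le Z$, which is (a).

For (c), replace the last row by $Q^BT\mathbf u$. The same argument expresses $p_mQ^BT$ as an operator with coefficients of degree at most $Z$. Outside $S$ the Wronskian can vanish only at zeros of $a$. Therefore $p_mQ^B$ divides $(aQ)^Z$.
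\end{proof}

From now on $N$ is an integer with $N\ge Z(rn^2,1)$. The map
\[j_N:\C[[z]]\to\C^N,\qquad\textstyle\sum a_\nu z^\nu\mapsto(a_0,\dots,a_{N-1}),\]
is then injective on each $e_i\Omega$. We write $W_N=j_N(W)$. By Lemma \ref{W}(d), the reduced echelon basis of $W_N$ has entries in $K$.

\section{\rm Bost's inequality and the height of $W$}\label{three}

The absolute values $|\ |_v$ of a number field $k'$ are taken to extend the usual ones of $\Q$, and have weights $n_v=[k'_v:\Q_v]/[k':\Q]$. The height of a subspace of $k'^N$ with basis $x_1,\dots,x_m$ is $\sum_vn_v\log|x_1\wedge\dots\wedge x_m|_v\ge0$. Here one takes the maximum norm at the finite places and the Euclidean norm at the infinite ones.

A finitely generated projective $O_{k'}$-module $\cM$ with Hermitian metrics has a norm at every place. Its degree is $\adeg\cM=-\sum_vn_v\log\|x\|_v$, for any non-zero $x\in\det\cM$.

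We use the following {\it inequality of Bost}, see \cite[Corollaire 8.4]{GR}, and \cite{J} for the normalization. Let $A$ be a semistable abelian variety of dimension $g_A$ over $k'$. Let $\cM$ be the module of invariant differentials on its N\'eron model, and give $\det\cM$ the metrics $\|x\|^2=2^{-g_A}|\int_{A(\C)}x\wedge\overline x|$. Then its degree, the Faltings height of $A$, is at least $-g_A\log2\pi$.

\begin{theorem}\label{height}
Put $H=3\tau rn^2N\,(h_S+\log(N\#G))$. Then $h(W_N)\le H$. If $[K:\Q]\le D$, then moreover $\|u\|\le\exp(DH)\,|j_Nu|$ for all $u\in W$.
\end{theorem}

The idempotent $\varepsilon=e_1+\dots+e_\tau$ lies in $\frac1{\#G}\Z[G]$ and is invariant under $g\mapsto g^{-1}$. Let $A$ be the quotient of the Jacobian of $Y$ by the image of $\#G(1-\varepsilon)$. Pullback along $Y\to A$ identifies the invariant differentials on $A$ with $\varepsilon\Omega$. Hence $g_A\le\tau rn^2$, whatever the genus of $Y$ is.

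Choose a number field $k'\supset K$ over which $Y$, $P$, the action of $G$ and the $e_i$ are defined, and over which $A$ is semistable. Its degree will play no role. Let $\cM$ be the module of N\'eron differentials of $A$. For each embedding of $k'$ we give it the $L^2$ norm on the corresponding Riemann surface $Y$. Put $\cM_i=\cM\cap e_i\Omega$, and let $m_i$ be its rank.

\begin{lemma}\label{degree}
$\sum_i\adeg\cM_i\ge-g_A(\log2\pi+\frac32\log\#G)$.
\end{lemma}
\begin{proof}
Fix an embedding of $k'$. The lattice $\Lambda=H^1(A,\Z)$ equals $H^1(Y,\Z)\cap\varepsilon H^1(Y,\Q)$. The intersection form of $Y$ is unimodular and $\varepsilon$ is self-adjoint for it. So the dual lattice of $\Lambda$ is $\varepsilon H^1(Y,\Z)\subset\frac1{\#G}\Lambda$. The matrix $J$ of the form on $\Lambda$ therefore satisfies $\det J\le(\#G)^{2g_A}$.

Let the rows of $R$ be the coordinates of a basis $\omega_1,\dots,\omega_{g_A}$ of $\varepsilon\Omega$ in a basis of $\Lambda$. The Gram matrix of the $\omega_l$ is $\frac i2RJ\overline R^t$, and $RJR^t=0$. Hence the Gram determinant equals
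\[2^{-g_A}\left|\det\begin{pmatrix}R\\ \overline R\end{pmatrix}\right|\sqrt{\det J}.\]
This is $\sqrt{\det J}$ times the square of the Faltings norm of $\omega_1\wedge\dots\wedge\omega_{g_A}$. Bost's inequality now gives $\adeg\cM\ge-g_A(\log2\pi+\frac12\log\#G)$.

In case B, $\cM_1=\cM$ and we are done. In case A the group $G$ acts on $A$ and on $\cM$, and $\#G\,e_i\in O_{k'}[G]$. Thus $\#G\cdot\cM\subset\bigoplus\cM_i\subset\cM$. The sum is orthogonal at every infinite place, since its terms are distinct isotypic parts. Passing from $\cM$ to the sum lowers the degree by at most $g_A\log\#G$.
\end{proof}

The estimate at the finite places is related to the theorem of Dwork and Robba \cite{DR} and to Lenstra's bound for the different in \cite{J}.

\begin{lemma}\label{local}
Put $R_v=\min(1,\min_{s\in S}|s|_v)$. The norm of $j_N$ on $\cM$ at the place $v$ is at most $c_v$, where
\[c_v=\sqrt N\,R_v^{-N}\ \ (v\mbox{ infinite}),\qquad c_v=|(N-1)!|_v^{-1}\,(|\#G|_vR_v)^{-N}\ \ (v\mbox{ finite}).\]
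\end{lemma}
\begin{proof}
Write $\omega=\sum a_\nu z^\nu dz$. If $v$ is infinite, the disc $|z|<R_v$ lifts to $Y$, and so $\|\omega\|^2\ge\pi\sum|a_\nu|^2R_v^{2\nu+2}/(\nu+1)$. This gives the first bound.

Let $v$ be finite and $\omega\in\cM$. Choose $b\in S\cup\{1\}$ with $|b|_v=R_v$ and put $t=z/b$. Let $O$ be the ring of integers of a finite extension of $k'_v$, with uniformizer $\varpi$. Let $B$ be the integral closure of $O[t]$ in the function field of $Y$ over this extension. By the reduced fibre theorem \cite{Ep,BLR}, the extension can be chosen so that $\varpi$ is a uniformizer of $B_{\mathfrak p}$ for every minimal prime $\mathfrak p$ of $\varpi B$. The residue field $\kappa$ of $O$ is perfect, so ${\rm Spec}\,B$ is smooth over $O$ at these primes.

{\it We claim that $\partial=\#G\frac d{dt}$ maps $B_{\mathfrak p}$ into itself.} Let $\widehat B$ and $\widehat B_0$ be the completions of $B_{\mathfrak p}$ and $O[t]_{(\varpi)}$. The rank $n_{\mathfrak p}$ of $\widehat B$ over $\widehat B_0$ is the order of a decomposition group, and so it divides $\#G$. Every finite extension of $\kappa(t)$ is simple, because this field has degree of imperfection one. As the ramification index is $1$, we get $\widehat B=\widehat B_0[x]$ for some $x$. Let $\Phi$ be the minimal polynomial of $x$.

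The element $\Phi'(x)$ is a unit times a power $\varpi^a$. By Euler's formula the trace maps $\Phi'(x)^{-1}\widehat B$ into $\widehat B_0$. Applied to $\varpi^{-a}$, this shows that $\varpi^a$ divides $n_{\mathfrak p}$. On the other hand $\frac d{dt}$ preserves $\widehat B_0$, and differentiating $\Phi(x)=0$ gives $\Phi'(x)\frac{dx}{dt}\in\widehat B$. The claim follows.

Since $A$ is semistable, $\omega$ is still a N\'eron differential over $O$. The map $Y\to A$ extends to a map from the smooth locus of ${\rm Spec}\,B$ to the N\'eron model. Hence $\omega\in\Omega^1_{B_{\mathfrak p}/O}$. By the claim, the functions
\[f_\nu=\partial^\nu(\#G\cdot\omega/dt),\qquad\nu\ge0,\]
lie in every $B_{\mathfrak p}$. On the generic fibre of ${\rm Spec}\,B$ their poles lie above $S$. The polynomial $q=\prod_s(1-bt/s)$ belongs to $O[t]$, and $B$ is normal. So $f_\nu$ times a high power of $q$ lies in $B$. As $q(0)=1$, the value $f_\nu(P)=(\#G\cdot b)^{\nu+1}\nu!\,a_\nu$ is integral. This gives the second bound.
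\end{proof}

\begin{prf}{Proof of Theorem \ref{height}}
One has $c_v\ge1$ and, by the product formula, $\sum_vn_v\log c_v\le N(h_S+\log(N\#G))$. Let $d_{i,v}$ be the norm at $v$ of the map induced by $j_N$ on $\det\cM_i$. Then $0<d_{i,v}\le c_v^{m_i}$. By the definitions,
\[h(j_Ne_i\Omega)+\adeg\cM_i=\sum_vn_v\log d_{i,v}.\]
We sum over $i$ and use Lemma \ref{degree}:
\[\sum_ih(j_Ne_i\Omega)+\sum_{i,v}n_v\log\frac{c_v^{m_i}}{d_{i,v}}=g_A\sum_vn_v\log c_v-\sum_i\adeg\cM_i\le H.\]
All terms on the left are non-negative. In particular $h(W_N)\le H$.

Now consider the embeddings of $k'$ which are the identity on $K$. Their total weight is at least $1/D$. By Lemma \ref{W}(d) they all give the same space $W\subset\C[[z]]$. They give the same norm on it, because $\|u\|^2$ is $\#G$ times the integral over $\C$ of the mean of $|u|^2$ over the branches of the algebraic function $u$. They also give the same $c_v$, as $S\subset K$.

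For the given embedding we conclude that $c_v^{m_1}/d_{1,v}\le\exp(DH)$. The singular values of $j_N$ on $W$ are at most $c_v$ and have product $d_{1,v}$. So the smallest is at least $\exp(-DH)$.
\end{prf}

\section{\rm Approximation of $W$ by local power series}\label{four}

We regard the elements of $\cH$ as square integrable holomorphic forms on $\C\setminus S$ with values in the flat unitary bundle defined by $\rho$.\\

\noindent (1) {\it The discs.} Choose a power $\epsilon$ of $\frac12$, with $1/\epsilon\ll1$, such that the points of $S\cup\{0\}$ are at least $100\epsilon$ apart and have absolute value at most $1/(100\epsilon)$. Each of our discs has the form $\Delta_i=\{|t_i|<1\}$, and $\lambda\Delta_i$ means $\{|t_i|<\lambda\}$.

The {\it singular discs} have coordinate $(z-s)/\epsilon$ with $s\in S$, or $1/(\epsilon z)$. For these we put $R_i=20$. The complement of their halves $\frac12\Delta_i$ is called the {\it core}. An {\it ordinary disc} has coordinate $(z-z_i)/r_i$, with $z_i\in\Q(i)$ and $r_i\in\Q_{>0}$ such that $R_i={\rm dist}(z_i,S)/r_i$ lies between $20$ and $40$. In both cases $R_i\Delta_i$ meets $S\cup\{\infty\}$ at most in its centre.

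We choose ordinary discs whose halves meet the core and together cover it, one of them with centre $0$. To do so, start with a square containing the core. Repeatedly quarter each square that meets the core and whose side exceeds $10^{-3}$ times its distance to $S$. Then use the centres of the resulting squares that meet the core. There are $O(\log\frac1\epsilon)$ sizes and $O(r)$ squares of each size. So the number of discs and their bit lengths are polynomial in $\ell$.

An {\it edge} is a pair $(i,j)$ such that $\Delta_j$ is ordinary and meets $\Delta_i$. The triangle inequality gives
\begin{equation}\label{inclusion}
2\Delta_j\subset\tfrac14R_i\Delta_i\quad\mbox{for every edge }(i,j).
\end{equation}

\noindent (2) {\it Local forms.} On $R_i\Delta_i$, a square integrable holomorphic form with values in the flat bundle can be written as
\[\alpha_i=\sum_{\nu\ge0}a_{i,\nu}\,t_i^{\nu+A_i}\,dt_i,\qquad a_{i,\nu}\in\C^n.\]
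Here $A_i$ is the semisimple matrix with eigenvalues in $(-1,0]$ for which $\exp(2\pi\sqrt{-1}A_i)$ is the local monodromy. It is $0$ for an ordinary disc. The local monodromies and the transition matrices between the discs are found by recording which half-lines a path crosses, and by following the sign of $\sqrt p$. They and the $A_i$ can be approximated in polynomial time.

Write $a_{i,\nu,\theta}$ for the component of $a_{i,\nu}$ belonging to the eigenvalue $\theta$ of $A_i$. In the invariant metric,
\begin{equation}\label{parseval}
\|\alpha_i\|_{\lambda\Delta_i}^2=\pi\sum_{\nu,\theta}|a_{i,\nu,\theta}|^2\,\frac{\lambda^{2(\nu+\theta+1)}}{\nu+\theta+1},
\end{equation}
and $1/(\theta+1)\ll1$ by Lemma \ref{size}.\\

\noindent (3) {\it The matching operator.} For an integer $M$, let $\cP$ be the space of families $\alpha=(\alpha_i)$ with $a_{i,\nu}=0$ for $\nu\ge M$. Its norm $|\alpha|$ is the Euclidean norm of all the coefficients. Let $\delta\alpha$ be the family, over all edges $(i,j)$, of the sequences of Taylor coefficients of $(\alpha_i-\alpha_j)/dt_j$ in the variable $t_j$. It is also given the Euclidean norm. Truncating the local expansions of $\omega\in\cH$ gives an element $\omega^M\in\cP$. The constants implied by $\ll$ do not depend on $M$.

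\begin{proposition}\label{gap}
Suppose that $M$ exceeds a suitable polynomial in $\ell$.\\
{\rm (a)} For $\omega\in\cH$ one has $|\omega^M|\ll\|\omega\|\ll|\omega^M|$ and $|\delta\omega^M|\ll2^{-M}|\omega^M|$.\\
{\rm (b)} For every $\alpha\in\cP$ there is an $\omega\in\cH$ with $|\alpha-\omega^M|\ll M|\delta\alpha|$.
\end{proposition}
\begin{proof}
(a). Apply (\ref{parseval}) on $R_i\Delta_i$. This gives $|\omega^M|\ll\|\omega\|$. It also shows that the terms omitted on the $i$th disc have norm $\ll4^{-M}\|\omega\|$ on $\frac14R_i\Delta_i$. Since the $\Delta_i$ cover $\PP^1$, it follows that $\|\omega\|\ll|\omega^M|+4^{-M}\|\omega\|$. The last term can be absorbed. Along an edge the difference of the truncations is, up to sign, the difference of the omitted terms. Its coefficients are bounded by using (\ref{inclusion}) and then (\ref{parseval}) on $2\Delta_j$.

(b). The half discs cover $\PP^1$. From a fixed bump function we get a partition of unity $(\varphi_i)$, subordinate to $(\Delta_i)$, with $|d\varphi_i|\ll1$. Put $\beta=\sum\varphi_i\alpha_i$. Of two distinct discs that meet, at least one is ordinary. On $\Delta_i$ one has
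\[\beta-\alpha_i=\sum_l\varphi_l(\alpha_l-\alpha_i),\qquad d\beta=\sum_ld\varphi_l\wedge(\alpha_l-\alpha_i).\]
Hence $\|\beta-\alpha_i\|_{\Delta_i}\ll|\delta\alpha|$. Moreover $d\beta$ is supported in the ordinary discs, and on each of them it has $L^2$ norm $\ll|\delta\alpha|$ in the local coordinate.

On $Y$, $\beta$ is a smooth equivariant form of type $(1,0)$. The Hodge decomposition gives $\beta=\omega+\partial f$, with $\omega\in\cH$ and $f$ a smooth equivariant function. The two terms are orthogonal. By Stokes' theorem,
\begin{equation}\label{stokes}
\tfrac12\|df\|^2=\|\partial f\|^2=\tfrac12\Big|\int_Y\langle d\beta,f\rangle\Big|\ll|\delta\alpha|\sum_{j\ {\rm ordinary}}\|f\|_{L^2(\Delta_j)}.
\end{equation}

Let $f_j$ be the mean value of $f$ on the ordinary disc $\Delta_j$. The Poincar\'e inequality for a disc gives $\|f-f_j\|_{L^2(\Delta_j)}\ll\|df\|$. If two ordinary discs $\Delta_i,\Delta_j$ meet, we apply it on $\frac14R_i\Delta_i$. It shows that $f_i$ and $f_j$ differ by $\ll\|df\|$ after parallel transport, which is an isometry.

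The core is connected. So there is a closed chain of polynomially many ordinary discs which starts at $\Delta_j$, goes once around a zero of $p$, and returns the same way. Transport along this chain is $-1$. Hence $2|f_j|\ll\|df\|$, and therefore $\|f\|_{L^2(\Delta_j)}\ll\|df\|$.

Now (\ref{stokes}) yields $\|\beta-\omega\|=\|\partial f\|\ll|\delta\alpha|$. Thus $\|\alpha_i-\omega\|_{\Delta_i}\ll|\delta\alpha|$ for every $i$. By (\ref{parseval}) this bounds the first $M$ coefficients as stated.
\end{proof}

\begin{corollary}\label{projector}
Let $\Pi$ be the orthogonal projection of $\cP$ onto $\{\omega^M\,|\,\omega\in\cH\}$. A matrix at distance $\ll M2^{-M/2}$ from $\Pi$ can be computed in time polynomial in $\ell$ and $M$.
\end{corollary}
\begin{proof}
Put $\Theta=(1+2^M\delta^*\delta)^{-1}$. For $\alpha\in\cP$ one has
\[|\Theta\alpha|^2+2^M|\delta\Theta\alpha|^2=\langle\alpha,\Theta\alpha\rangle\le|\alpha|^2,\]
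so $\|\delta\Theta\|\le2^{-M/2}$. Proposition \ref{gap}(b) gives $\|(1-\Pi)\Theta\|\ll M2^{-M/2}$. Proposition \ref{gap}(a) gives $\|\delta\Pi\|\ll2^{-M}$, so that $\Pi(1-\Theta)=2^M(\delta\Pi)^*\delta\Theta$ has norm $\ll2^{-M/2}$. Hence $\|\Theta-\Pi\|\ll M2^{-M/2}$.

It suffices to compute $\delta^*\delta$ with error at most $2^{-2M}$ and to invert a matrix over $\Q(i)$. The columns of $\delta$ are made of the Taylor coefficients of the functions $t_i^{\nu+A_i}dt_i/dt_j$ with $\nu<M$, multiplied by transition matrices. These coefficients come from binomial series. By (\ref{inclusion}) the functions are holomorphic on $2\Delta_j$, with $L^2$ norm $\ll10^M$. So polynomially many coefficients, each with polynomially many digits, are enough.
\end{proof}

\begin{theorem}\label{exact}
Given $N$ and $D\ge[K:\Q]$, the reduced echelon basis of $W_N$, and the field generated over $k$ by its entries, can be computed in time polynomial in $\ell$, $N$ and $D$.
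\end{theorem}
\begin{proof}
By Lemma \ref{size}, the number $H$ of Theorem \ref{height} is bounded by a polynomial in $\ell$ and $N$. Let $\Pi_W$ be the orthogonal projection of $\C^N$ onto $W_N$.

{\it Approximation.} Take $M\ge N$ and as in Proposition \ref{gap}. Define $T:\cP^I\to\C^N$ as follows. For each $l\in I$, apply $\Pi$ to the $l$th entry and take the $l$th component of the resulting form on the disc with centre $0$. Add these forms, divide by $dz$ and apply $j_N$.

By Lemma \ref{W}(c) the image of $T$ is $W_N$. By that lemma, Proposition \ref{gap}(a) and Theorem \ref{height}, each $x\in W_N$ has a preimage of norm $\ll\exp(DH)|x|$. So the non-zero singular values of $T$ lie between $2^{-b_0}$ and $2^{b_0}$, where $b_0$ is a polynomial in $\ell,N,D$ that does not depend on $M$. It follows that
\[\|\,1-(1+2^{b+2b_0}TT^*)^{-1}-\Pi_W\|\le2^{-b}.\]
By Corollary \ref{projector}, with $M$ a large enough polynomial, we can therefore compute $\Pi_W$ to $b$ bits in time polynomial in $\ell,N,D,b$.

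{\it Recognition.} Let the columns of $E$ be the echelon basis of $W_N$. The entries of $E$ are, up to sign, quotients of Pl\"ucker coordinates, so they have height at most $H$. Since $\Pi_W=E(E^*E)^{-1}E^*$, the entries of $\Pi_W$ have height polynomial in $\ell$ and $N$. They lie in the compositum of $K$ and its complex conjugate, which has degree at most $D^2$.

By \cite{KLL}, the minimal polynomial of an algebraic number is found, in time polynomial in bounds for its degree and height, from an approximation with polynomially many digits. We apply this to integer combinations of the entries and the generator of $k$. A primitive element is built by adding these numbers one at a time, each with a coefficient between $0$ and $D^4$ which maximizes the degree. Each entry is then expressed in the primitive element by factoring its minimal polynomial \cite{L} and selecting the right root numerically. This gives $\Pi_W$ exactly. Linear algebra gives $E$ and the field generated by its entries.
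\end{proof}

\section{\rm Construction of the operator and of the covering}\label{five}

In both procedures $N$ is a sufficiently large fixed polynomial in $n$ and $r$. We write $K_1\subset K$ for the field produced by Theorem \ref{exact}. Step 3 below is the eigenring method, see \cite{Si}. Step 4 is a standard search for a splitting element, compare \cite{GI}.

\begin{algorithm}\label{procA}
The operator, from an irreducible datum and a bound $D$.
{\rm
\begin{enumerate}
\item Compute $W_N$ by Theorem \ref{exact}. Put $m=\dim W$, $\mu=m/n$ and $Z=Z(m,1)$.
\item Find a non-zero operator of order $m$, with polynomial coefficients of degree at most $Z$, which annihilates $W$. Let $a$ be its leading coefficient.
\item Solve the equations $(aQ)^ZTu=\sum_{j<m}q_ju^{(j)}$, where $u$ runs through a basis of $W$. The unknowns are $T\in{\rm End}(W)$ and polynomials $q_j$ of degree at most $Z(Z+r+1)$. Let $T_1,T_2,\dots$ be the echelon basis of the space of all $T$ that occur.
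\item Find a combination $T$ of the $T_i$, with coefficients in $\{0,\dots,\mu^2\}$, which has $\mu$ distinct eigenvalues. Let $\theta$ be one of them, and put $K'=K_1(\theta)$ and $U=\ker(T-\theta)$.
\item Return an operator $L$ of order $n$, with polynomial coefficients of degree at most $Z(n,4)$, which annihilates $\sqrt p\,U$.
\end{enumerate}}
\end{algorithm}

\begin{prf}{Proof of Theorem \ref{main}}
Steps 2, 3 and 5 ask that certain functions vanish. For any values of the unknowns, each of these functions lies in a $G$-stable space of dimension at most $2m$ whose growth is polynomial in $n$ and $r$. In step 3 this space is $(aQ)^ZW+(\sum q_j\frac{d^j}{dz^j})W$. By Lemma \ref{wronski}(a), vanishing is equivalent to the vanishing of polynomially many Taylor coefficients. For $N$ large enough, these steps are therefore linear systems of polynomial size, with coefficients known from $W_N$.

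Step 2 has a solution by Lemma \ref{wronski}(b). A solution $T$ of step 3 commutes with analytic continuation. With Lemma \ref{wronski}(c) this shows that the $T_i$ form a basis of ${\rm End}_G(W)$. Since $W$ is a sum of $\mu\ge1$ copies of $\rho$, this algebra is isomorphic to the algebra of $\mu\times\mu$ matrices.

{\it Step 4 is done as follows.} The number $\nu(T)$ of distinct eigenvalues of $T$ is the rank of the matrix $({\rm tr}\,T^{i+j})_{0\le i,j<\mu}$. Its minors have degree at most $\mu^2$ in $T$. So on any line $T+cT'$, the maximum of $\nu$ is attained for some $c\in\{0,\dots,\mu^2\}$. In particular the coordinates of any $T$ can be replaced, one after the other, by integers in this range without lowering $\nu(T)$.

Start with $T=0$. As long as $\nu(T)<\mu$, replace $T$ by its semisimple part. As a $\mu\times\mu$ matrix it has an eigenspace $V'$ of dimension $w\ge2$. The diagonal blocks of the $T_i$ belonging to $V'$ span ${\rm End}(V')$, on which the quadratic form $w\,{\rm tr}(x^2)-({\rm tr}\,x)^2$ is not zero. Hence some $T'$ among the $T_i$ and the $T_i+T_j$ has a block with at least two eigenvalues. First order perturbation theory gives $\nu(T+cT')>\nu(T)$ for small $c\ne0$. The same then holds for some $c\in\{0,\dots,\mu^2\}$. We find $T'$ and $c$ by trial, and reduce the coordinates again. There are fewer than $\mu$ rounds. Each begins with small integer coordinates and takes polynomial time.

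The eigenspace $U$ is now a single copy of $\rho$. Hence $\sqrt p\,U$ is a copy of $\rho_0$, of growth at most $4$. By Lemma \ref{wronski}(b), step 5 has a solution $L$. Its solution space is $\sqrt p\,U$, so it has monodromy $\rho_0$. Finally $[K':\Q]\le\mu D$.
\end{prf}

\begin{algorithm}\label{procB}
The covering, from transitive permutations and a bound $D\ge[K:\Q]$.
{\rm
\begin{enumerate}
\item Compute $W_N$ by Theorem \ref{exact}. Let $u_1,\dots,u_m$ be the corresponding basis of $W$.
\item For $c=0,1,\dots,md^2$ compute the minimal polynomial over $\C(z)$ of $y_c=Q\sqrt p\,\sum_ic^{i-1}u_i$. Return the first one that has degree $d$.
\end{enumerate}}
\end{algorithm}

The output can be checked by path tracking, as in \cite{GV}. We need a bound for the cost of this.

\begin{lemma}\label{verify}
Let $F\in K'[z][y]$ be monic and separable in $y$, where $K'\subset\C$ is a number field. Let points $s_j$ and loops $\gamma_j$ be given as in \S1. In polynomial time one can decide whether the roots of $F$ are unramified outside the $s_j$ and $\infty$, and if so, compute their permutations along the $\gamma_j$ up to simultaneous conjugation.
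\end{lemma}
\begin{proof}
Here $\ll$ refers to the bit length of all the data, including $F$. Construct the discs of \S\ref{four} for the set consisting of the $s_j$ and the zeros of the discriminant of $F$, leaving out the conditions on the point $0$. At the centre of an ordinary disc $\Delta_i$, the reciprocals of the distances between the roots are $\ll1$. Each root extends to a holomorphic function on $R_i\Delta_i$ of absolute value $\ll1$, since $F$ is monic. By (\ref{inclusion}), polynomially many terms of its Taylor series identify its continuation to the centre of each neighbouring ordinary disc. These terms are computed by Newton's method.

A small circle around one of the zeros is followed by a chain of boundedly many discs. This decides ramification there. Each $\gamma_j$ can be drawn with boundedly many segments. After detours around the unramified zeros, it is followed by a chain of polynomially many discs.
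\end{proof}

\begin{prf}{Proof of Theorem \ref{covers}}
Suppose first that $D\ge[K:\Q]$. The functions $y_c$ lie in $\C(X)$, are integral over $\C[z]$, and are $O(|z|^{r+2})$ at $\infty$. Their minimal polynomials are thus monic in $y$, of degree at most $d$ in $y$ and at most $d(r+2)$ in $z$. For any polynomial $F$ within these degree bounds, $F(z,y_c)$ has at most $2d^2(r+2)$ poles on $X$. So it is zero as soon as it vanishes to a higher order at the base point. Step 2 of Procedure \ref{procB} is therefore linear algebra over $K_1$.

By Lemma \ref{W}(b), two distinct embeddings of $\C(X)$ over $\C(z)$ agree on $y_c$ for fewer than $m$ values of $c$. Hence one of the $y_c$ has degree $d$, and the procedure returns an equation for $X$.

If no bound is known, run the procedure for $D=1,2,3,\dots$, and abandon any run that fails or exceeds its polynomial time bound. Test each output by Lemma \ref{verify}, and stop when its monodromy is the given one. Conjugacy of two tuples, one of them transitive, is tested by trying the $d$ possible images of one sheet. The process stops at the latest for $D=d\,[K_X:\Q]$.
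\end{prf}

\begin{prf}{Proof of Theorem \ref{heights}}
The twist adds $6$ to $r$, adds at most $6\log(r+6)$ to $h_S$, doubles $\#G$, and does not change $\Q(\chi)$. The degree bounds are visible in the procedures.

Both procedures start from the echelon basis of $W_N$, whose entries have height at most $H$, from $Q$ and $p$, and from integers that are polynomial in $nr$. They reach $L$ or $F$ in an absolutely bounded number of stages. Each stage forms products of truncated series, solves a linear system, or takes an eigenvalue, and all dimensions are polynomial in $nr$. For the solution of a homogeneous system we take a vector of the echelon basis. A stage then replaces a height bound $H'$ by $(2nr)^{O(1)}(1+H')$.

Theorem \ref{height} now gives the bound for $h(L)$. For $h(F)$ one uses in addition that $\tau=1$ and $\#G\le2\cdot d!$.
\end{prf}

\section{\rm Consequences and examples}\label{six}

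We return to the notation of \S1.

\begin{corollary}
The orbit under ${\rm Gal}(\overline\Q/\Q)$ of a dessin d'enfant with $d$ edges, given as a permutation triple, can be listed in time polynomial in $d$ and the length of the orbit. The same holds for the equations of the corresponding Belyi maps.
\end{corollary}
\begin{proof}
Translate the branch points to $1,2,\infty$ and take $k=\Q$. The length of the orbit is $[K_X:\Q]$. Compute $F$ by Theorem \ref{covers}. Apply Lemma \ref{verify} to the image of $F$ under each embedding of $K'$ in $\C$, and remove repetitions.
\end{proof}

\begin{corollary}
The bound $D$ in Theorem \ref{main} can be omitted from the input, if one allows a running time polynomial in $\ell$, $[K_\rho:\Q]$ and $\#G$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{covers} to the regular representation of $G$. The field of moduli of this covering lies in $K_\rho$. We obtain a field $K'\supset k$ of polynomial degree such that ${\rm Aut}(\C/K')$ preserves the Picard--Vessiot field inside $\C((z))$. This group permutes the isotypic parts of that field. There are at most $\#G$ of them, and each determines its irreducible differential module. Hence $D=\#G\cdot[K':\Q]$ is a valid bound.
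\end{proof}

\begin{examples}{\rm
(1). {\it Rigid tuples.} Let $C_1,\dots,C_r,C_\infty$ be the conjugacy classes in $G$ of the local monodromies. Suppose that they are rational, and that the given tuple is, up to conjugation in $G$, the only generating tuple in these classes with product one. By the branch cycle argument, every $\sigma\in{\rm Aut}(\C/k)$ preserves the isomorphism class of the $G$-covering. It also fixes the values of $\chi$. So $K_\rho=k$, and Theorem \ref{main} computes the operator in time polynomial in $\ell$ alone. This applies to every faithful irreducible representation of $G$, whatever the number of accessory parameters of the equation.

(2). {\it Klein's quartic.} Take $G=G_{168}\subset{\rm SL}_3(\C)$ and branch type $[2,3,7]$. The Picard--Vessiot curve is Klein's quartic, and its holomorphic differentials form a single irreducible representation. They vanish to orders $0,1,2$ at the points with ramification index $2$ or $3$, and to orders $0,1,3$ at those with index $7$. If the latter lie above $\infty$, the functions $\omega/dz$ have local exponents
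\[-\tfrac12,0,\tfrac12\ \|\ -\tfrac23,-\tfrac13,0\ \|\ \tfrac87,\tfrac97,\tfrac{11}7.\]
Up to projective equivalence their annihilator is the equation of Hurwitz, see \cite[\S5.2]{PST}. Step 2 of Procedure \ref{procA} is the general form of this construction. The twist makes sure that the representation occurs among the differentials, and steps 3 and 4 remove its multiplicity.}
\end{examples}

\begin{remarks}{\rm
The exponents in the running times have not been optimized, and the procedures have not been implemented. The operator $L$ has polynomially many apparent singularities, but we do not claim that their number is minimal. We do not know whether the bound $D$ can be omitted from the input of Theorem \ref{main} without the dependence on $\#G$.}
\end{remarks}

\end{document}
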